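\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}

\title{Star discrepancy below the Halton--Hammersley order\\ with applications to quadrature in UQ}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct sets of $N$ points in the three-dimensional unit cube with star discrepancy $O(N^{-1}(\log N)^{3/2})$. In every dimension $d\ge3$, we construct sets with star discrepancy $O(N^{-1}(\log N/\log\log N)^{d-1})$. Thus the order $N^{-1}(\log N)^{d-1}$, which was attained by Halton and Hammersley in 1960 and has long been conjectured to be optimal, is not optimal for any $d\ge 3$. The exponent $3/2$ is the one predicted by the competing conjecture that arises from the small ball inequality. The proofs apply concentration inequalities to the remainder of Smolyak's algorithm on new families of random nets. As an application, we reduce the work of multilevel quadrature for parametric partial differential equations.
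\end{abstract}

\section{Introduction}

We study how accurately an integral over $[0,1]^d$ can be approximated by an average of $N$ function values. For a multiset $X$ of $N$ points in $[0,1)^d$, let
\[
\D_X(\bm x):=\#\big(X\cap[\bm 0,\bm x)\big)-Nx_1\cdots x_d,\qquad
D(X):=\sup_{\bm x\in[0,1]^d}|\D_X(\bm x)|,
\]
and let $D(N,d)$ be the infimum of $D(X)$ over all such $X$. By the Koksma--Hlawka inequality, the \emph{star discrepancy} $D(X)/N$ controls the quadrature error for functions with integrable mixed derivatives.

A general approach to such problems is Smolyak's algorithm \cite{Smolyak,WW}. Nobile, Tempone, and Wolfers \cite{NTW} extended it to arbitrary multilinear problems and showed that the number of inputs affects the convergence rate only through a power of the logarithm. In the present case, their analysis gives the error $N^{-1}(\log N)^{2(d-1)}$. This raises the question of which power is really necessary. For the recovery of functions in mixed Sobolev spaces, the answer has recently been found \cite{DKU,KNU,Dung}. For the quadrature problem above, the question is much older, and Beck and Chen \cite{BC} call it the Great Open Problem of discrepancy theory.

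The constructions of Halton and Hammersley \cite{Halton,Hammersley} give
\begin{equation}\label{eq:halton}
D(N,d)\lesssim(\log N)^{d-1}.
\end{equation}
Here and below, $\lesssim$ and $O(\cdot)$ hide factors that depend only on $d$. To our knowledge, later constructions have improved only this factor. Roth \cite{Roth} proved the lower bound $(\log N)^{(d-1)/2}$, and Schmidt \cite{Schmidt} proved that \eqref{eq:halton} is sharp for $d=2$. For $d\ge3$, Roth's exponent was increased by a small positive amount in \cite{BL,BLV}, following \cite{Beck}. The classical conjecture is that \eqref{eq:halton} is sharp for all $d$ \cite{BC,NiedBook}, and Levin \cite{Levin} showed that it is sharp for Halton's construction. A competing conjecture, suggested by the small ball inequality \cite{BLV}, predicts the order $(\log N)^{d/2}$. The related small ball problem for the Brownian sheet was recently solved in \cite{BNU}.

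In the first part of this work, we disprove the classical conjecture in all dimensions $d\ge3$ by showing (Theorem~\ref{thm:general})
\begin{equation}\label{eq:A}
D(N,d)\lesssim\Big(\frac{\log N}{\log\log N}\Big)^{d-1}.
\end{equation}
We use nets with $n$ digits in a large base $b$. Each digit is divided into layers, and each layer is a Faure net with a random shift that depends on all previous layers. The discrepancy then consists of a part of size $n^{d-1}$, with a constant that is independent of $b$, and a sum of independent terms. For $d\ge3$, the second part remains negligible when $b$ is a small power of $n$.

In the second part, we prove our main result (Theorem~\ref{thm:three}),
\begin{equation}\label{eq:B}
D(N,3)\lesssim(\log N)^{3/2}.
\end{equation}
In three dimensions there are nets with about $n^2/2$ free signs. We show that their discrepancy function is of size $n^{3/2}$, apart from rare spikes around individual points. We remove these spikes by moving quadruples of points that have been placed in advance at alternating corners of boxes. Both results also yield infinite sequences in dimension $d-1$ that satisfy the same bounds.

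Several ingredients come from earlier work. Nets and their direct products are studied in \cite{Faure,Nied87}, and random digit shifts and scramblings in \cite{Chen,Owen}. Combining independent local randomization with large deviation bounds is a method of Beck, see \cite{BC}. The nets of Section~\ref{ssec:nets} are a finite field version of the parametrization of generic triples of flags by Fock and Goncharov \cite{FG}. Reserving flexible configurations for a final correction is the idea of the absorption method in combinatorics \cite{RRS}.

Section~\ref{sec:sparse} relates the error of a net to the remainder of Smolyak's algorithm. Sections~\ref{sec:layers} and~\ref{sec:three} contain the proofs of \eqref{eq:A} and \eqref{eq:B}. Section~\ref{sec:UQ} applies them to parametric PDEs.

\section{Sparse approximation and nets}\label{sec:sparse}

Let $A$ be an alphabet with $b\ge1$ letters and let $n\ge d\ge 2$. For strings $y,z\in A^n$, we denote by $u(y,z)\in\{0,\dots,n\}$ the length of their longest common prefix. For $\bm y,\bm z\in(A^n)^d$, we define $\bm u(\bm y,\bm z)$ componentwise. Inequalities, minima, and the addition of scalars are also understood componentwise, and $|\bm s|:=s_1+\dots+s_d$.

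A set $P\subset(A^n)^d$ is a \emph{net of order $n$} if, for all $\bm z$ and all $\bm s\in\N_0^d$ with $|\bm s|=n$, exactly one $\bm p\in P$ satisfies $\bm u(\bm p,\bm z)\ge\bm s$. This implies
\begin{equation}\label{eq:net}
\#\{\bm p\in P:\bm u(\bm p,\bm z)\ge\bm s\}=b^{n-|\bm s|}\qquad\text{for }|\bm s|\le n.
\end{equation}
If $b\ge d$ is prime, nets of every order exist \cite{Faure}.

Let $E_s$ be the operator that averages a function on $A^n$ over all digits after the first $s$. We set $\Delta_0:=E_0$ and $\Delta_s:=E_s-E_{s-1}$. Smolyak's algorithm for these operators is
\[
S_n:=\sum_{|\bm s|\le n}\Delta_{s_1}\otimes\dots\otimes\Delta_{s_d}.
\]
It preserves the mean value $\bar F$ of a function $F$ on $(A^n)^d$. By \eqref{eq:net}, the average of $S_nF$ over a net is also $\bar F$. Therefore,
\begin{equation}\label{eq:error}
\sum_{\bm p\in P}F(\bm p)-b^n\bar F=\sum_{\bm p\in P}(F-S_nF)(\bm p).
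\end{equation}
As in \cite{WW}, we group the multi-indices omitted from $S_n$ according to their first partial sum that exceeds $n$. This gives
\begin{equation}\label{eq:remainder}
\Id-S_n=\sum_{\nu=1}^d\ \sum_{s_1+\dots+s_\nu=n}\Delta_{s_1}\otimes\dots\otimes\Delta_{s_{\nu-1}}\otimes(\Id-E_{s_\nu})\otimes\Id\otimes\dots\otimes\Id .
\end{equation}
We apply this identity to products $F=F_1\otimes\dots\otimes F_d$ of functions $F_\nu\colon A^n\to[0,1]$ with the following property.
\begin{itemize}
\item \textbf{Assumption 1 (Locality):} There are $\eta\in(0,1]$, $\bm z\in(A^n)^d$, and $\bm U\in\N_0^d$ such that $u(y,y')\ge s\ge0$ implies
\[
|F_\nu(y)-F_\nu(y')|\le\eta^{s+1}\,\one\big[s\le\min\{U_\nu,u(y,z_\nu)\}\big].
\]
\end{itemize}
We write $\omega(\bm U):=\#\{\bm t\in\N_0^d:\bm t\le\bm U,\ n-d<|\bm t|\le n\}$.

\begin{pro}\label{pro:remainder}
Under Assumption 1, the term of \eqref{eq:remainder} with indices $s_1,\dots,s_\nu$, applied to $F$ and evaluated at $\bm y$, has absolute value at most
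\[
\eta^{n+1}\,\one\big[\bm t\le\min\{\bm U,\bm u(\bm y,\bm z)\}\big],\qquad
\bm t:=\big((s_1-1)_+,\dots,(s_{\nu-1}-1)_+,s_\nu,0,\dots,0\big).
\]
In particular, the error \eqref{eq:error} has absolute value at most $2^db^{d-1}\eta^{n+1}\omega(\bm U)$.
\end{pro}
\begin{proof}
The right-hand side in Assumption 1 bounds $|(\Id-E_s)F_\nu(y)|$. Since it depends only on the first $s$ digits of $y$, it also bounds $\Delta_{s+1}F_\nu=E_{s+1}(\Id-E_s)F_\nu$. Together with $|F_\nu|,|\Delta_0F_\nu|\le1$, this proves the first claim. Each $\bm t$ satisfies $n-d<|\bm t|\le n$ and arises from fewer than $2^d$ terms. The second claim thus follows from \eqref{eq:net}.
\end{proof}

The first bound in the next lemma does not depend on $b$. This is the source of the gain in \eqref{eq:A}.

\begin{lem}\label{lem:count}
Let $P$ be a net, let $\bm z\in(A^n)^d$, and write $\bm u_{\bm p}:=\bm u(\bm p,\bm z)$. Then
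\[
\sum_{\bm p:\,|\bm u_{\bm p}|\ge n}\omega(\bm u_{\bm p})\lesssim n^{d-1},\qquad
\sum_{\bm p:\,|\bm u_{\bm p}|<n}\omega(\bm u_{\bm p})^2\lesssim b^{d-1}n^{d-1}.
\]
\end{lem}
\begin{proof}
If $|\bm u_{\bm p}|\ge n$, every $\bm t$ counted by $\omega(\bm u_{\bm p})$ can be increased to some $\bm s\le\bm u_{\bm p}$ with $|\bm s|=n$, and each $\bm s$ arises from $O(1)$ choices of $\bm t$. There are $O(n^{d-1})$ multi-indices $\bm s$, and each of them satisfies $\bm s\le\bm u_{\bm p}$ for exactly one $\bm p$. If $|\bm u_{\bm p}|<n$, every counted $\bm t$ satisfies $|\bm u_{\bm p}-\bm t|\le d-2$, so $\omega(\bm u_{\bm p})\lesssim1$. Finally, $\sum_{\bm p}\omega(\bm u_{\bm p})\lesssim b^{d-1}n^{d-1}$ by \eqref{eq:net}.
\end{proof}

Our constructions provide only special cardinalities. The following standard argument, which goes back to \cite{Roth}, removes this restriction.

\begin{lem}\label{lem:transfer}
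Let $\psi(N)$ be the right-hand side of \eqref{eq:A} or \eqref{eq:B}. Suppose that for every large $M$ there is a multiset $X$ of at least $M$ points in $[0,1)^d$ with $D(X)\lesssim\psi(M)$. Then there is an infinite sequence in $[0,1)^{d-1}$ whose first $N$ terms satisfy $D\lesssim\psi(N)$, and $D(N,d)\lesssim\psi(N)$, for all $N\ge16$.
\end{lem}
\begin{proof}
Order $X$ by the last coordinate, and let $y$ be the last coordinate of the $k$-th point. The first $k$ points include all points with last coordinate less than $y$, and none with last coordinate greater than $y$. Hence $|k-y\,\#X|\le D(X)$, and their projections to $[0,1)^{d-1}$ satisfy $D\le2D(X)$. We concatenate the first $M$ projected points for $M=2^{2^l}$, $l=l_0,l_0+1,\dots$. Since $D$ is subadditive and $\psi(2^{2^l})$ grows geometrically with bounded ratios, this gives the desired sequence. Appending the coordinate $(k-1)/N$ to its $k$-th term, for $k\le N$, proves the last claim.
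\end{proof}

\section{Layered nets in arbitrary dimension}\label{sec:layers}

Let $q$ be the smallest prime with $q\ge d$, and fix a net $P_0$ of order $n$ over $\mathbb Z_q=\{0,\dots,q-1\}$. We regard a string over $\mathbb Z_q^k$ as $k$ strings over $\mathbb Z_q$, which we call its \emph{layers}. Starting from the one-point net $P^{(0)}$ over a one-letter alphabet, we define
\[
P^{(k)}:=\big\{(\bm p,\bm y+\bm\theta_{\bm p}):\bm p\in P^{(k-1)},\ \bm y\in P_0\big\},\qquad k=1,\dots,r.
\]
The shifts $\bm\theta_{\bm p}\in(\mathbb Z_q^n)^d$ are independent and uniform, and they are added digitwise. Each $P^{(k)}$ is a net over $\mathbb Z_q^k$: prefixes of total length $n$ determine first $\bm p$ and then $\bm y$.

Let $b:=q^r$ and $N:=b^n$. We read a letter $(a_1,\dots,a_r)$ as the base $b$ digit $\sum_ka_kq^{k-1}$, so that \emph{later layers are more significant}. Reading strings as base $b$ expansions turns $P^{(r)}$ into a set $X$ of $N$ points in $[0,1)^d$.

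Fix $\bm x\in[0,1]^d$. By the layers of $x_\nu$ we mean those of its first $n$ digits in base $b$; if $x_\nu=1$, they may be chosen arbitrarily. Let $M_k$ be $N$ times the probability that a point lies in $[\bm 0,\bm x)$ when its first $k$ layers are drawn uniformly from $P^{(k)}$ and its remaining layers are independent and uniform. Then
\[
M_r=\#\big(X\cap[\bm0,\bm x)\big),\qquad |M_0-Nx_1\cdots x_d|\le d.
\]
Fix $k\ge1$ and set $\eta:=q^{-(r-k)}$. For $\bm p\in P^{(k-1)}$ and $y\in\mathbb Z_q^n$, let $F_{\bm p,\nu}(y)$ be the probability that the number with first layers $(p_\nu,y)$ and uniform remaining layers is less than $x_\nu$. With $F_{\bm p}:=\bigotimes_\nu F_{\bm p,\nu}$, we have
\[
M_k-M_{k-1}=\sum_{\bm p\in P^{(k-1)}}Y_{\bm p},\qquad
Y_{\bm p}:=\eta^{-n}\Big(\sum_{\bm y\in P_0}F_{\bm p}(\bm y+\bm\theta_{\bm p})-q^n\bar F_{\bm p}\Big).
\]

Let $\bm u_{\bm p}$ be the vector of common prefix lengths of $\bm p$ and the first $k-1$ layers of $\bm x$, and let $\bm z$ be layer $k$ of $\bm x$. We claim that $F_{\bm p}$ satisfies Assumption 1 with $\eta$, $\bm z$, and $\bm U=\bm u_{\bm p}$. Suppose that $y$ and $y'$ share their first $s<n$ digits, and complete both with the same remaining layers. The two resulting numbers share their first $s$ digits in base $b$, and also the layers $k+1,\dots,r$ of digit $s+1$. These form an initial segment of their base $q$ expansions. If exactly one of the numbers is less than $x_\nu$, then $x_\nu$ has the same initial segment. This requires $s\le u_{\bm p,\nu}$ and $s\le u(y,z_\nu)$. It also prescribes $s+1$ digits of each remaining layer, which is an event of probability $\eta^{s+1}$. The claim follows.

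Proposition~\ref{pro:remainder}, applied over the alphabet $\mathbb Z_q$, now gives
\begin{equation}\label{eq:Y}
|Y_{\bm p}|\lesssim\eta\,\omega(\bm u_{\bm p})
\end{equation}
for every value of the shift. Next, we apply Lemma~\ref{lem:count} to $P^{(k-1)}$. The terms with $|\bm u_{\bm p}|\ge n$ sum to $O(\eta n^{d-1})$. Given $P^{(k-1)}$, the other terms are independent and have mean zero, and the squares of their bounds sum to $O(\eta^2b^{d-1}n^{d-1})$. By Hoeffding's inequality,
\begin{equation}\label{eq:layer}
|M_k-M_{k-1}|\lesssim q^{-(r-k)}\Big(n^{d-1}+\sqrt{b^{d-1}n^{d-1}\log N}\Big)
\end{equation}
with probability at least $1-N^{-d-2}$.

\begin{thm}\textbf{(Discrepancy of layered nets)}\label{thm:general}
With probability at least $1-1/N$,
\begin{equation}\label{eq:general}
D(X)\lesssim n^{d-1}+b^{(d-1)/2}n^{d/2}\sqrt{\log b}.
\end{equation}
Consequently, for every $d\ge3$ and all $N\ge16$,
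\[
D(N,d)\lesssim\Big(\frac{\log N}{\log\log N}\Big)^{d-1},
\]
and the same bound holds for the first $N$ terms of an infinite sequence in $[0,1)^{d-1}$.
\end{thm}
\begin{proof}
With the stated probability, \eqref{eq:layer} holds for all $k\le r$ and all $\bm x\in\{1/N,\dots,1\}^d$. Rounding a point with positive coordinates up to this grid changes $\D_X$ by at most $d$. Summation over $k$ proves \eqref{eq:general}.

Given a large $M$, let $b$ be the largest power of $q$ with $b\le(\log M)^{1/4}$, and let $n:=\lceil\log M/\log b\rceil$. Then $N\ge M$, $n\lesssim\log M/\log\log M$, and $b\le n^{1/3}$. For $d\ge3$ we obtain $b^{d-1}\log b\le n^{d/3}\le n^{d-2}$, so \eqref{eq:general} gives $D(X)\lesssim n^{d-1}$. It remains to apply Lemma~\ref{lem:transfer}.
\end{proof}

\begin{rem}\textbf{(Two dimensions)}
For $d=2$, the second term in \eqref{eq:general} is at least $\log N$ for every $b$, in agreement with Schmidt's theorem.
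\end{rem}

\section{The exponent \texorpdfstring{$3/2$}{3/2} in three dimensions}\label{sec:three}

Throughout this section, $d=3$, $w$ is a sufficiently large integer, and
\[
n:=w^{30},\qquad m:=n/w,\qquad W:=w^3=n^{1/10},\qquad b:=3^{w+1},\qquad N:=b^m=3^{n+m}.
\]
We call an event \emph{overwhelming} if it fails with probability $O(e^{-5n})$. Strings over the field $\F=\{0,1,2\}$ are ordered lexicographically.

\subsection{Random nets}\label{ssec:nets}

Let $\chi_{i,j}\in\{\pm1\}\subset\F$, for $0\le i<n$ and $1\le j\le n-i$, be independent uniform signs. Starting from the standard basis $e_{0,1},\dots,e_{0,n}$ of $\F^n$, we set
\[
e_{i+1,j}:=\chi_{i,j}e_{i,j}-\chi_{i,j+1}e_{i,j+1},\qquad 1\le j<n-i.
\]
By induction, $e_{i,j}$ is supported in the positions $j,\dots,j+i$ and is nonzero at both ends. In particular, the vectors with a fixed $i$ are linearly independent. Let $L_{i+1}$ be a linear form on $\F^n$ with $L_{i+1}e_{i,j}=\chi_{i,j}$ for all $j$, chosen by a fixed rule from these data. Since $L_{i+1}e_{i+1,j}=0$, another induction shows that $e_{i,1},\dots,e_{i,n-i}$ is a basis of $\ker L_1\cap\dots\cap\ker L_i$.

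A \emph{scrambling} is a bijection of $\F^n$ that permutes each digit by a permutation depending on the preceding digits \cite{Owen}. Scramblings form a group, preserve $u$, and commute with the operators $E_s$. Let $\pi_1,\pi_2,\pi_3$ be uniform scramblings and let $\sigma_1,\dots,\sigma_n\in\F$ be uniform, all independent. For $v\in\F^n$, we define
\[
\bm p(v):=\big(\pi_1(L_1v+\sigma_1,\dots,L_nv+\sigma_n),\ \pi_2(v_1,\dots,v_n),\ \pi_3(v_n,\dots,v_1)\big).
\]
The description of the supports shows that, for $i+j+k\le n$,
\begin{equation}\label{eq:span}
\bm u(\bm p(v),\bm p(v'))\ge(i,j,k)\iff v-v'\in\operatorname{span}\{e_{i,j'}:j<j'\le n-i-k\}.
\end{equation}
The span is trivial when $i+j+k=n$. Hence $P:=\{\bm p(v):v\in\F^n\}$ is a net of order $n$. Its distribution is invariant under scramblings of the three coordinates.

We now condition on $\pi_1,\pi_2,\pi_3$ and fix $\bm z\in(\F^n)^3$. We call the variables $\sigma_{i+1},\chi_{i,1},\dots,\chi_{i,n-i}$ \emph{row $i$}. The \emph{chain} of row $i$ consists of the points $\bm p(v^j)$, $0\le j\le n-i$, that are defined by $\bm u(\bm p(v^j),\bm z)\ge(i,j,n-i-j)$. The vectors $v^j$ are determined by the earlier rows. By \eqref{eq:span}, $v^j-v^{j-1}=a_je_{i,j}$ for some $a_j\in\F$. The next unscrambled digits $\xi_j:=L_{i+1}v^j+\sigma_{i+1}$ therefore satisfy
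\begin{equation}\label{eq:walk}
\xi_j=\xi_{j-1}+a_j\chi_{i,j}.
\end{equation}
We always reveal row $i$ in the order $\xi_0,\chi_{i,1},\chi_{i,2},\dots$. Given the earlier rows, these variables are independent and uniform. Thus, \emph{along the distinct points of the chain, the digits $\xi_j$ form a simple random walk on $\F$ with a uniform starting point}.

\subsection{Decomposition of the discrepancy}

Fix a net $P_0$ of order $m$ over $\F$. For each $\bm c\in P_0$, let $P_{\bm c}$ be an independent copy of $P$, which we call an \emph{atom}. For $y\in\F^n$, let $\iota_{\bm c,\nu}(y)\in[0,1)$ be the number whose $a$-th digit in base $b$, written in ternary, is the $a$-th block of $w$ digits of $y$ followed by the $a$-th digit of $c_\nu$. We study the random set
\[
X:=\big\{(\iota_{\bm c,\nu}(p_\nu))_{\nu=1}^3:\bm c\in P_0,\ \bm p\in P_{\bm c}\big\}
\]
of $N$ points. Sums over $\bm p$ run over the disjoint union of the atoms, and we write $\iota$ for $\iota_{\bm c,\nu}$.

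The map $\iota$ is increasing. If $u(y,y')=s<n$, then the first differing base $b$ digits of $\iota y$ and $\iota y'$ differ by at least $3$. With $\lambda(s):=b^{-s/w}$, this gives
\begin{equation}\label{eq:gap}
2\lambda(s+w)\le|\iota y-\iota y'|\le\lambda(s-w).
\end{equation}

Fix a point $\bm x$ of the grid $\Gamma:=[0,1]^3\cap(2N)^{-1}\mathbb Z^3$, which has at most $e^{4n}$ elements. For each atom, choose $z_\nu\in\F^n$ such that $\iota z_\nu$ is nearest to $x_\nu$. Let $U_\nu$ be the largest integer $s\le n$ with $|x_\nu-\iota z_\nu|\le\lambda(s-2w)$. The vectors $\bm z$ and $\bm U$ depend on $\bm c$ and $\bm x$, but are not random. For a point $\bm p$ of the atom, we set
\[
\bm u(\bm p):=\min\{\bm u(\bm p,\bm z),\bm U\},\qquad \ell(\bm p):=|\bm u(\bm p)|-n.
\]
By \eqref{eq:gap} and the triangle inequality, we have for $0\le s\le n$
\begin{equation}\label{eq:metric}
|x_\nu-\iota p_\nu|\le\lambda(s+w)\ \Longrightarrow\ u_\nu(\bm p)\ge s\ \Longrightarrow\ |x_\nu-\iota p_\nu|\le2\lambda(s-2w).
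\end{equation}
If $\bm U\ge\bm s$, there are at most three possibilities for the first $(\lfloor s_\nu/w\rfloor-2)_+$ digits of $c_\nu$. For $|\bm s|\le n$, the net property of $P_0$ leaves $O(3^{(n-|\bm s|)/w})$ such atoms. Applying \eqref{eq:net} in each of them, we obtain
\begin{equation}\label{eq:count}
\#\{\bm p:\bm u(\bm p)\ge\bm s\}\lesssim9^{\,n-|\bm s|}\qquad\text{for }|\bm s|\le n.
\end{equation}

For each atom, let $F_\nu(y):=\one[\iota y<x_\nu]$ and $F:=F_1\otimes F_2\otimes F_3$. The function $F_\nu$ agrees with $\one[y<z_\nu]$ except possibly at $z_\nu$. If it is not constant on the strings that share $s$ digits with $z_\nu$, then $|x_\nu-\iota z_\nu|\le\lambda(s-w)$, and hence $U_\nu\ge\min\{s+2,n\}$. In particular, Assumption 1 holds with $\eta=1$.

A \emph{site} is a triple $\bm s=(i,j,k)\in\N_0^3$ with $|\bm s|=n$ and $k\ge2$; we say that it lies in row $i$. We define
\[
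T_{\bm s}(\bm p,F):=\sum_{\bm p'}\Delta_{i+1}F_1(p'_1)\;\Delta_{j+1}F_2(p'_2)\;(F_3-E_{k-2}F_3)(p'_3),
\]
where $\bm p'$ runs over the nine points of the atom of $\bm p$ with $\bm u(\bm p',\bm p)\ge(i,j,k-2)$. Clearly $|T_{\bm s}|\le9$. From now on, sums over $\bm s$ run over sites. We claim that
\begin{equation}\label{eq:decomp}
\D_X(\bm x)=\sum_{\bm p}\ \sum_{\bm s\le\bm u(\bm p)}T_{\bm s}(\bm p,F)+O(n).
\end{equation}
Indeed, the sum of $3^n\bar F$ over all atoms is the quantity $M_1$ of Section~\ref{sec:layers}, for nets of order $m$ with $q=3$, $r=w+1$, and zero shift. By \eqref{eq:Y}, it differs from $Nx_1x_2x_3$ by $O(1+3^{-w}m^2)=O(1)$. We then apply \eqref{eq:error} and \eqref{eq:remainder} in each atom. The terms with $\nu=3$ and $s_1,s_2\ge1$ correspond to the sites. They vanish unless $\bm s\le\bm U$, and they give the sum in \eqref{eq:decomp}. Each of the other $O(n)$ terms contributes $O(1)$ over all atoms together, by Proposition~\ref{pro:remainder} and \eqref{eq:count}.

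We will often use the following observation. If $|\bm u|=n+\ell$ with $\ell\ge0$, each coordinate of a site $\bm s\le\bm u$ takes at most $\ell+1$ values, and each value occurs for at most $\ell+1$ such sites.

\subsection{Concentration}

In this subsection, we condition on the scramblings and reveal the atoms one after another, each row by row. We write $\delta_i(\bm p):=i+u_2(\bm p)+u_3(\bm p)-n$, and we call $\bm p$ \emph{alive} in row $i$ if $u_1(\bm p)\ge i$ and $\delta_i(\bm p)\ge0$. This is known before row $i$ is revealed. A point that is alive in row $i$ belongs to the chain of that row, and at most $\delta_i(\bm p)+1$ sites of that row satisfy $\bm s\le\bm u(\bm p)$.

\begin{lem}\label{lem:life}
With overwhelming probability,
\begin{equation}\label{eq:life}
\sum_{\ell(\bm p)>W}\ell(\bm p)\lesssim n,\qquad
\sum_{\ell(\bm p)\ge0}\big(\min\{\ell(\bm p),W\}+1\big)^3\lesssim n^2 .
\end{equation}
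The same holds for a single atom if $\bm u(\bm p)$ is replaced by $\bm u(\bm p,\bm z')$, for any fixed $\bm z'\in(\F^n)^3$.
\end{lem}
\begin{proof}
The points that are alive in some row $i\in\{0,\dots,n\}$ are those with $\ell(\bm p)\ge0$. By \eqref{eq:count}, their number is at most a deterministic $K\lesssim n^2$. If such a point is alive in $\tau(\bm p)+1$ rows, then $\ell(\bm p)=\tau(\bm p)+\delta_0(\bm p)_+$. Applying \eqref{eq:count} to the triples $(0,j,n-j)$ gives $\sum_{\bm p}\delta_0(\bm p)_+\lesssim n$.

A living point survives to the next row only if its digit $\xi_j$ takes one prescribed value. By \eqref{eq:walk}, this has conditional probability at most $1/2$ at the moment when the digit is revealed. Let $G\in\N_0$ be a random variable with $\Pr(G\ge t)=2^{-t}$, and put
\[
\varphi(t):=\tfrac12\min\{t^{11}/n,\,t\},\qquad \Phi(t):=\E\,e^{\varphi(t+G)}.
\]
Assign the value $\Phi(t)$ to a living point that has survived $t$ times, and the value $e^{\varphi(t)}$ to a point that died after surviving $t$ times. Add factors $\Phi(0)$ so that there are always $K$ factors. Since $\Phi(t)=\frac12\Phi(t+1)+\frac12e^{\varphi(t)}$ and $\Phi(t+1)\ge e^{\varphi(t)}$, the product is a supermartingale. Consequently,
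\[
\E\exp\Big(\sum_{\ell(\bm p)\ge0}\varphi(\tau(\bm p))\Big)\le\Phi(0)^K\le\Big(1+\frac{\E[G^{11}e^{G/2}]}{2n}\Big)^K=e^{O(n)}.
\]
Markov's inequality and the bound $\varphi(t+t')\lesssim\varphi(t)+t'$ show that $\sum_{\ell(\bm p)\ge0}\varphi(\ell(\bm p))\lesssim n$ with overwhelming probability. This implies \eqref{eq:life}, because $W^{10}=n$. For a single atom, the proof is the same with \eqref{eq:net} in place of \eqref{eq:count}.
\end{proof}

\begin{lem}\label{lem:shallow}
With overwhelming probability, the terms of \eqref{eq:decomp} with $\delta_{s_1}(\bm p)\le W$ sum to $O(n^{3/2})$.
\end{lem}
\begin{proof}
Consider such a term with $\bm s=(i,j,k)$. Then $\bm p=\bm p(v^j)$. By \eqref{eq:span}, the nine points $\bm p'$ have the parameters $v^j+ae_{i,j+1}+a'e_{i,j+2}$. Hence
\[
T_{\bm s}(\bm p,F)=\sum_{a,a'\in\F}h(a,a')\,g(\xi_j+a\chi_{i,j+1}+a'\chi_{i,j+2}).
\]
Here $|h|\le1$, and $h$ is determined by the earlier rows. The function $g\colon\F\to[-1,1]$ represents $\Delta_{i+1}F_1$. It has sum zero and does not depend on $j$. Since $\frac12(g(\xi+1)+g(\xi-1))=-\frac12g(\xi)$, the average of $T_{\bm s}$ over $\chi_{i,j+1}$ and $\chi_{i,j+2}$ equals $H_{\bm s}g(\xi_j)$, where $H_{\bm s}\in[-4,4]$ is determined by the earlier rows.

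For each parity of $j$, the quantities $T_{\bm s}-H_{\bm s}g(\xi_j)$ are bounded martingale differences. By \eqref{eq:count}, there are $O(n^2)$ of them. Azuma's inequality shows that their sum is $O(n^{3/2})$ with overwhelming probability.

In one row of one atom, we group the remaining terms $H_{\bm s}g(\xi_j)$ by the distinct points of the chain. Their sum takes the form $Z=\sum_{\mu\ge0}A_\mu g(\zeta_\mu)$, where $\zeta_0,\zeta_1,\dots$ is a simple random walk with a uniform starting point. The coefficients are determined by the earlier rows. The coefficient of $\bm p$ vanishes unless $\bm p$ is alive and $\delta_i(\bm p)\le W$, in which case its absolute value is at most $4(\delta_i(\bm p)+1)$. The variables $D_0:=g(\zeta_0)$ and $D_\mu:=g(\zeta_\mu)+\frac12g(\zeta_{\mu-1})$ are martingale differences bounded by $3/2$, and
\[
Z=\sum_\mu B_\mu D_\mu,\qquad B_\mu:=\sum_{\mu'\ge\mu}(-\tfrac12)^{\mu'-\mu}A_{\mu'},\qquad \sum_\mu B_\mu^2\le4V,\qquad V:=\sum_\mu A_\mu^2 .
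\]
By Hoeffding's lemma, $\exp(tZ-5t^2V)$ has conditional expectation at most $1$ for every real $t$. We multiply over all rows and atoms and take $t=\pm n^{-1/2}$. With overwhelming probability,
\[
\Big|\sum Z\Big|\le5n^{-1/2}\sum V+5n^{3/2}.
\]
In the rows where $\bm p$ is alive, the numbers $\delta_i(\bm p)$ are distinct elements of $\{0,\dots,\ell(\bm p)\}$. Thus $\sum V\lesssim n^2$ by \eqref{eq:life}.
\end{proof}

The remaining terms belong to points that are unusually close to $\bm x$. We replace them by quantities that do not depend on $\bm x$,
\[
\alpha_{\bm s}(\bm p):=T_{\bm s}(\bm p,F^{\bm p}),\qquad F^{\bm p}_\nu(y):=\one[y<p_\nu].
\]

\begin{pro}\label{pro:spikes}
With overwhelming probability,
\[
\D_X(\bm x)=\sum_{\ell(\bm p)>W}\ \sum_{\bm s\le\bm u(\bm p)}\alpha_{\bm s}(\bm p)+O(n^{3/2}).
\]
\end{pro}
\begin{proof}
Lemma~\ref{lem:shallow} covers all terms of the points with $\ell(\bm p)\le W$, and at most $(W+1)^2$ terms of each other point. By \eqref{eq:life}, there are $O(n/W)$ other points. The claim therefore holds with $T_{\bm s}(\bm p,F)$ in place of $\alpha_{\bm s}(\bm p)$.

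Fix $\bm p$, write $\bm u=\bm u(\bm p)$, and replace $F_\nu$ by $F^{\bm p}_\nu$ for $\nu=1,2,3$ in turn. The difference $G_\nu:=F_\nu-F_\nu^{\bm p}$ is supported on the strings that share $u_\nu$ digits with $p_\nu$, so $|E_aG_\nu|\le3^{a-u_\nu}$ for all $a$. If one of the nine points has $G_3(p'_3)\ne0$, then $\bm u(\bm p',\bm p)\ge\bm s$, and hence $\bm p'=\bm p$. It follows that
\[
T_{\bm s}(\bm p,F)-\alpha_{\bm s}(\bm p)=\Delta_{i+1}F^{\bm p}_1(p_1)\,\Delta_{j+1}F^{\bm p}_2(p_2)\,G_3(p_3)+O\Big(\sum_\nu3^{s_\nu-u_\nu}\Big).
\]
The first term telescopes in $j$ within each row. The sum over $\bm s\le\bm u$ is thus $O(\ell(\bm p))$, and we conclude with \eqref{eq:life}.
\end{proof}

\subsection{Sparse approximation of the spikes}

For exceptional points, the sum $\sum_{\bm s\le\bm u}\alpha_{\bm s}(\bm p)$ can be much larger than $n^{3/2}$. We now select a sparse family of terms that accounts for all large values.

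We identify a site with its first two coordinates. A \emph{piece} is a set of sites of the form
\[
\{i_0\le i\le i_1,\ j_0\le j\le j_1,\ k\le k_1\},\qquad i_1-i_0<\sqrt n.
\]
There are at most $(n+1)^5$ pieces, and each has at most $n^{3/2}$ sites. A piece $\Sigma$ is \emph{bad} for $\bm p$ if $|\sum_{\bm s\in\Sigma}\alpha_{\bm s}(\bm p)|>n$. We denote by $Q(i_0,j_0)$ the set of sites with $i\ge i_0$ and $j\ge j_0$. A site $(i,j)$ is \emph{flagged} for $\bm p$ if $Q(i+3\sqrt n,j+3\sqrt n)$ contains a bad piece. These notions do not depend on $\bm x$.

\begin{lem}\label{lem:flag}
For each $\bm p$ there are integers $\beta_{\bm s}(\bm p)\in[-10,10]$, which vanish unless $\bm s$ is flagged and $\bm s\ge W$, such that
\[
\Big|\sum_{\bm s\le\bm u}\big(\alpha_{\bm s}(\bm p)-\beta_{\bm s}(\bm p)\big)\Big|\lesssim\sqrt n\,\ell\qquad\text{whenever }\ell:=|\bm u|-n\ge1.
\]
\end{lem}
\begin{proof}
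We first show that the unflagged sites $\bm s\le\bm u$ contribute $O(\sqrt n\,\ell)$ to the sum of the $\alpha_{\bm s}(\bm p)$. This is clear for $\ell\le\sqrt n$. Otherwise, we divide the sites $\bm s\le\bm u$ into $O(\ell/\sqrt n)$ strips of at most $\sqrt n$ rows. For the strip that starts in row $i_0$, let $j_0\ge0$ be minimal such that $Q(i_0,j_0)$ contains no bad piece. The sites of the strip with $j\ge j_0$ are unflagged and form a piece that is not bad, so they contribute at most $n$. If $(i,j)$ is any other unflagged site of the strip, then $Q(i-\sqrt n,j-\sqrt n)$ contains a bad piece and $Q(i+3\sqrt n,j+3\sqrt n)$ does not. By monotonicity, at most $4\sqrt n$ sites on each diagonal $i-j=\text{const}$ have this property. The sites $\bm s\le\bm u$ meet at most $2\ell+1$ diagonals, which proves the claim.

In each row, the flagged sites form an initial interval. On this interval, we round the partial sums of $\alpha_{\bm s}(\bm p)$ to nearest integers and let $\beta_{\bm s}(\bm p)$ be their increments. This causes an error of at most $1$ per row. Finally, we set $\beta_{\bm s}(\bm p):=0$ if some $s_\nu<W$, which affects $O(W\ell)$ sites $\bm s\le\bm u$.
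\end{proof}

Let $\mathcal G$ be the event that, for every atom and every $\bm z'$, only $O(\sqrt n)$ points of the atom satisfy $|\bm u(\bm p,\bm z')|>n+\sqrt n$. There are $3^{m+3n}\le e^{4n}$ choices of the atom and of $\bm z'$. With a suitable constant, Lemma~\ref{lem:life} therefore gives $\Pr(\mathcal G)=1-O(e^{-n})$.

Returning to our fixed $\bm x$, we call $\bm p$ \emph{marked} if $-3W\le\ell(\bm p)\le W$ and $Q(u_1(\bm p)+2\sqrt n,u_2(\bm p)+2\sqrt n)$ contains a piece that is bad for $\bm p$.

\begin{lem}\label{lem:marks}
With overwhelming probability, either $\mathcal G$ fails or only $O(n^{5/4})$ points are marked.
\end{lem}
\begin{proof}
For each atom and each $\nu\in\{1,2\}$, attach an independent uniform sign to every string of length less than $n$. As an exception, the prefixes of $z_\nu$ of length less than $U_\nu$ receive the sign $+1$. Let $\rho$ be the scrambling that replaces a digit $a$ by $2-a$ whenever the preceding string has the sign $-1$. Applying $\rho$ preserves the distribution of the atoms, the event $\mathcal G$, and all vectors $\bm u(\bm p)$. We may therefore fix atoms that satisfy $\mathcal G$ and use only the randomness of $\rho$.

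Fix $\bm p$ with $-3W\le\ell(\bm p)\le W$. Let $\epsilon_{\nu,a}$ be the sign of the prefix of $p_\nu$ of length $a$, and set $\epsilon_{\nu,n}:=1$. The signs with $u_\nu(\bm p)<a<n$ are independent and uniform. Two strings are compared at their first differing digit, so
\[
\one[\rho y<\rho p_\nu]=\frac12+\sum_{a=0}^n\epsilon_{\nu,a}f_{\nu,a}(y),\qquad |f_{\nu,a}(y)|=\tfrac12\one[u(y,p_\nu)=a],
\]
where the functions $f_{\nu,a}$ do not depend on $\rho$. We have $\Delta_{s+1}f_{\nu,a}=0$ for $a<s$, and $|\Delta_{s+1}f_{\nu,a}|\le2\cdot3^{s-a}$ for $a\ge s$. For a piece $\Sigma\subset Q(u_1(\bm p)+2\sqrt n,u_2(\bm p)+2\sqrt n)$, it follows that
\[
Z:=\sum_{\bm s\in\Sigma}\alpha_{\bm s}(\rho\bm p)=\sum_{a,a'}C_{a,a'}\,\epsilon_{1,a}\epsilon_{2,a'},\qquad
|C_{a,a'}|\lesssim\sum_{(i,j)\in\Sigma,\ i\le a,\ j\le a'}3^{i-a}3^{j-a'} .
\]
Young's convolution inequality gives $\|Z\|_{L^2}^2\lesssim\#\Sigma\le n^{3/2}$. By Bonami's inequality \cite[Theorem 9.21]{OD}, a polynomial of degree at most two in independent uniform signs satisfies $\|Z\|_{L^t}\le(t-1)\|Z\|_{L^2}$ for $t\ge2$. Taking $t=c_0n^{1/4}$ with a small $c_0>0$, we obtain $\Pr(|Z|>n)\le\exp(-c_0n^{1/4})$. By \eqref{eq:count}, there are $O(n^29^{3W})$ points with $\ell(\bm p)\ge-3W$. Since $W=n^{1/10}$, the expected number of marked points is at most $\mu:=\exp(-c_0n^{1/4}/2)$.

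Whether $\bm p$ is marked depends only on its signs $\epsilon_{\nu,a}$ with $a\ge u_\nu(\bm p)+2\sqrt n$. Suppose that another point $\bm p'$ with $\ell(\bm p')\ge-3W$ depends on one of these signs. Then $\bm p'$ lies in the same atom, and $u(p'_\nu,p_\nu)\ge u_\nu(\bm p')+2\sqrt n$ for some $\nu\in\{1,2\}$. If $\bm z'$ arises from $\bm z$ by replacing $z_\nu$ with $p_\nu$, then
\[
|\bm u(\bm p',\bm z')|\ge n-3W+2\sqrt n>n+\sqrt n.
\]
On $\mathcal G$, there are only $O(\sqrt n)$ such points $\bm p'$. By greedy coloring, we can divide the points into $O(\sqrt n)$ classes such that the points of each class depend on disjoint sets of signs. A class contains at least $K$ marked points with probability at most $\mu^K$. We take for $K$ a large multiple of $n^{3/4}$.
\end{proof}

\begin{pro}\label{pro:summary}
With probability $1-O(e^{-n})$, the following statements hold for all $\bm x\in\Gamma$.
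\begin{enumerate}
\item[(i)] If the numbers $\vartheta_{\bm p,\bm s}$ satisfy $\one[\bm s\le\bm u(\bm p)]\le\vartheta_{\bm p,\bm s}\le\one[\bm s\le\bm u(\bm p)+W]$, then
\[
\Big|\D_X(\bm x)-\sum_{\bm p,\bm s}\beta_{\bm s}(\bm p)\,\vartheta_{\bm p,\bm s}\Big|\lesssim n^{3/2}.
\]
\item[(ii)] Only $O(n^2)$ pairs $(\bm p,\bm s)$ satisfy $\beta_{\bm s}(\bm p)\ne0$ and $\bm s\le\bm u(\bm p)+W$.
\end{enumerate}
\end{pro}
\begin{proof}
With the stated probability, $\mathcal G$ and all previous estimates hold for all $\bm x\in\Gamma$. By Proposition~\ref{pro:spikes}, Lemma~\ref{lem:flag}, and \eqref{eq:life},
\[
\D_X(\bm x)=\sum_{\ell(\bm p)>W}\ \sum_{\bm s\le\bm u(\bm p)}\beta_{\bm s}(\bm p)+O(n^{3/2}).
\]
This sum has $O(\sum_{\ell(\bm p)>W}\ell(\bm p)^2)=O(n^2)$ terms. It suffices to show that there are only $O(n^{3/2})$ further pairs as in (ii).

A point with $\ell(\bm p)>W$ contributes $O(W\ell(\bm p))$ further pairs, which gives $O(Wn)$ in total. Now let $(\bm p,\bm s)$ be a pair as in (ii) with $\ell(\bm p)\le W$. From $\bm s\le\bm u(\bm p)+W$ and $|\bm s|=n$ we obtain $\ell(\bm p)\ge-3W$ and $\bm s\ge\bm u(\bm p)-3W$. Since $\bm s$ is flagged, $\bm p$ is marked. Each marked point contributes $O(W^2)$ pairs, and $W^2n^{5/4}\le n^{3/2}$.
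\end{proof}

\subsection{Removal of the spikes}

It remains to subtract the sum in Proposition~\ref{pro:summary}(i) by moving points. Consider a box $B=\prod_\nu(a_\nu,a'_\nu]$, and call a corner even or odd according to the number of its coordinates $a'_\nu$. We have
\[
\one_B(\bm x)=\prod_{\nu=1}^3\big(\one[a_\nu<x_\nu]-\one[a'_\nu<x_\nu]\big).
\]
Hence, replacing four points at the even corners by four points at the odd corners subtracts $\one_B(\bm x)$ from the number of points in $[\bm0,\bm x)$. The reverse replacement adds $\one_B(\bm x)$. We call either operation a \emph{switch}. Since different atoms can be shifted in different ways, four sets distributed like $X$ suffice to provide switches of all shapes.

We assign to each $\bm c\in P_0$ a \emph{type} $(\bm l,\pm)$ with $\bm l\in\{0,\dots,m-1\}^3$. We require that all types occur among the points of $P_0$ with any prescribed prefixes of total length at most $m-w$. A uniform random assignment fails with probability at most $2m^3(m+1)^33^m\exp(-3^w/(2m^3))<1$, so we can fix an assignment with this property.

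In an atom of type $(\bm l,\pm)$, let $J_\nu$ add $2\in\F$ to digit $l_\nu w+1$ of coordinate $\nu$. For each of the four sets $\mathfrak e\subset\{1,2,3\}$ of even cardinality, we define $X_{\mathfrak e}$ by modifying the atoms of $X$. In an atom with sign $+$ we apply the maps $J_\nu$ with $\nu\in\mathfrak e$, and in an atom with sign $-$ those with $\nu\notin\mathfrak e$. As the $J_\nu$ are scramblings, each $X_{\mathfrak e}$ has the same distribution as $X$.

Let $I=\prod_\nu[a_\nu,a_\nu+b^{-l_\nu})\subset[0,1)^3$ be a cell with $a_\nu\in b^{-l_\nu}\mathbb Z$ and $|\bm l|\le m-3w$, and fix a sign. The corner cell $\prod_\nu[a_\nu,a_\nu+b^{-l_\nu-1})$ prescribes prefixes of $\bm c$ of total length $|\bm l|+3\le m-w$. Some atom of type $(\bm l,\pm)$ has these prefixes, and by \eqref{eq:net} it has at least $3^{w^2}$ points in the corner cell. On these points, $J_\nu$ acts as the translation by $\frac23b^{-l_\nu}$ in coordinate $\nu$. Each of them thus provides a switch in the multiset $\bigcup_{\mathfrak e}X_{\mathfrak e}$ that subtracts $\pm\one_B$, where
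\begin{equation}\label{eq:core}
\prod_\nu\big[a_\nu+b^{-l_\nu-1},\ a_\nu+\tfrac23b^{-l_\nu}\big]\subset B\subset I.
\end{equation}
We call the left-hand side the \emph{core} of $I$, and we call these switches the \emph{pool} of $I$ with the given sign. Different switches, whether in the same pool or not, use different points of the multiset.

\begin{thm}\textbf{(Discrepancy in three dimensions)}\label{thm:three}
There is an absolute constant $C$ such that
\[
D(N,3)\le C(\log N)^{3/2}\qquad\text{for all }N\ge2.
\]
The same bound holds for the first $N$ terms of an infinite sequence in $[0,1)^2$.
\end{thm}
\begin{proof}
We keep the parameters of this section and fix a realization for which all four sets $X_{\mathfrak e}$ satisfy Proposition~\ref{pro:summary}. Let $Y$ be the multiset union of the $32$ sets $X_{\mathfrak e}+\bm\theta$ with $\bm\theta\in\{0,\frac12\}^3$. It contains the pools of all cells translated by any $\bm\theta$. We correct $Y$ on the cube $\Omega:=[\frac12,1]^3$, which lies in all the translated unit cubes.

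Consider one of the $32$ sets and a pair with $\beta_{\bm s}(\bm p)\ne0$ for this set. Let $R$ be the closed box with side lengths $4\lambda(s_\nu-2w)$ that is centered at the position of $\bm p$ in $Y$. By \eqref{eq:metric}, $R$ contains every $\bm x\in\Omega$ for which $\bm s\le\bm u(\bm p)$ holds at $\bm x-\bm\theta$. We ignore the pair if $R\cap\Omega=\emptyset$. Otherwise, we set
\[
l_\nu:=\lfloor s_\nu/w\rfloor-w.
\]
Then $\bm l\ge0$ because $\bm s\ge W$. Moreover, $|\bm l|\le m-3w$, and the sides of $R$ are shorter than $b^{-l_\nu}/12$.

Since $b$ is odd, translation by $\frac12$ moves the grid $b^{-l_\nu}\mathbb Z$ by half of its mesh size. Modulo $1$, every interval of length at most $\frac1{12}$ lies in $[\frac1b,\frac23]$ or in $[\frac1b,\frac23]+\frac12$. Therefore, $R$ lies in the core of a cell $I$ with side lengths $b^{-l_\nu}$ of one of the eight translated grids. As the interior of $I$ meets $\Omega$, this cell lies in the corresponding translated unit cube. We request $|\beta_{\bm s}(\bm p)|$ switches from the pool of $I$ with the sign of $\beta_{\bm s}(\bm p)$. By \eqref{eq:core}, every box $B$ of this pool satisfies $R\subset B\subset I$. Since $b^{-l_\nu}\le\lambda(s_\nu-W+w)$, the implications \eqref{eq:metric} give
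\begin{equation}\label{eq:sandwich}
\one[\bm s\le\bm u(\bm p)]\le\one_B(\bm x)\le\one[\bm s\le\bm u(\bm p)+W]\qquad\text{for }\bm x\in\Omega,
\end{equation}
where $\bm u(\bm p)$ is computed at $\bm x-\bm\theta$.

All requests can be met by distinct switches. Indeed, fix a box $B$ in a pool that is used. It meets $\Omega$ and has corners in $(2N)^{-1}\mathbb Z^3$, so it contains a point $\bm x\in\Omega\cap\Gamma$. By \eqref{eq:sandwich} and Proposition~\ref{pro:summary}(ii) at the points $\bm x-\bm\theta\in\Gamma$, only $O(n^2)$ switches are requested from this pool. The pool contains at least $3^{w^2}$ switches.

Let $Y'$ result from performing all requested switches. For each pair, we take $\vartheta_{\bm p,\bm s}$ to be the average of $\one_B(\bm x)$ over its switches, or zero if the pair was ignored. By \eqref{eq:sandwich}, we may apply Proposition~\ref{pro:summary}(i) to each of the $32$ sets. Summing the results gives
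\[
\Big|\#\big(Y'\cap[\bm0,\bm x)\big)-4N\sum_{\bm\theta}\prod_\nu(x_\nu-\theta_\nu)\Big|\lesssim n^{3/2}\qquad\text{for }\bm x\in\Omega\cap\Gamma.
\]
All points of $Y'$ lie in $(2N)^{-1}\mathbb Z^3$, so rounding up extends this bound to all $\bm x\in\Omega$. By inclusion and exclusion, the box $\prod_\nu[\frac12,x_\nu)$ contains $32N\prod_\nu(x_\nu-\frac12)+O(n^{3/2})$ points of $Y'$. Rescaling $Y'\cap[\frac12,1)^3$ to the unit cube, we obtain $4N+O(n^{3/2})$ points with $D\lesssim n^{3/2}$.

Finally, given a large $M$, we choose the smallest $w$ with $3^n\ge M$. Then $n=w^{30}\lesssim\log M$, and the theorem follows from Lemma~\ref{lem:transfer}.
\end{proof}

\begin{rem}\textbf{(Constants)}
The parameters of this section were chosen to keep the proof short, and the resulting constant is very large. Both theorems are asymptotic statements. We do not claim an advantage over classical nets at practical values of $N$.
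\end{rem}

\section{Application to parametric PDEs}\label{sec:UQ}

Let $d\ge3$, and let $f(\bm y)$ be a scalar quantity of interest of the solution of a PDE with a uniformly distributed parameter $\bm y\in[0,1]^d$. For functions with continuous mixed first derivatives, the Koksma--Hlawka inequality \cite{NiedBook} gives
\[
\Big|\int f-\frac1N\sum_{\bm y\in X}f(\bm y)\Big|\le\frac{D(X)}N\|f\|,\qquad
\|f\|:=\sum_{\mathfrak e\subset\{1,\dots,d\}}\int|\partial_{\mathfrak e}f(\bm y_{\mathfrak e},\bm 1)|\,d\bm y_{\mathfrak e}.
\]
As in \cite{NTW}, we assume that a PDE solver with $M$ mesh points provides approximations $f_M$ with $\|f-f_M\|\lesssim M^{-\kappa}$, at the work $O(M^\gamma)$ per sample. In this section, constants may also depend on the problem. We write $\psi(N):=(\log N)^{3/2}$ for $d=3$ and $\psi(N):=(\log N/\log\log N)^{d-1}$ for $d\ge4$.

\begin{thm}\textbf{(Multilevel quadrature)}\label{thm:UQ}
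Let $\gamma<\kappa$. For small enough $\epsilon>0$, there is a deterministic multilevel formula that approximates $\int f$ with error $O(\epsilon)$ and whose calls of the PDE solver require the work $O(\epsilon^{-1}\psi(\epsilon^{-1}))$.
\end{thm}
\begin{proof}
Let $M_l:=\lceil2^{l/\kappa}\rceil$, $g_0:=f_{M_0}$, and $g_l:=f_{M_l}-f_{M_{l-1}}$, so that $\|g_l\|\lesssim2^{-l}$. Fix $\theta\in(\gamma/\kappa,1)$. For $0\le l\le\lceil\log_2\epsilon^{-1}\rceil$, we integrate $g_l$ with $N_l:=\lceil2^{-\theta l}\epsilon^{-1}\psi(\epsilon^{-1})\rceil$ points from Theorem~\ref{thm:general} or~\ref{thm:three}. For small $\epsilon$ we have $16\le N_l\le\epsilon^{-2}$, and thus $\psi(N_l)\lesssim\psi(\epsilon^{-1})$. The error is $O(\epsilon+\epsilon\sum_l2^{(\theta-1)l})$, and the work is $O(\epsilon^{-1}\psi(\epsilon^{-1})\sum_l2^{(\gamma/\kappa-\theta)l})$. Both sums are bounded.
\end{proof}

\begin{rem}\textbf{(Comparison)}
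For $d=3$, the multilinear Smolyak algorithm of \cite{NTW} has the work bound $\epsilon^{-1}|\log\epsilon|^4$ under these assumptions. Classical low discrepancy points give $\epsilon^{-1}|\log\epsilon|^2$, and Theorem~\ref{thm:UQ} gives $\epsilon^{-1}|\log\epsilon|^{3/2}$.
\end{rem}

\section{Conclusion}

We have shown that the order $(\log N)^{d-1}$ for the discrepancy of $N$ points can be improved in every dimension $d\ge3$, and that the order $(\log N)^{3/2}$ is attainable in dimension three. We have not determined the exact order of $D(N,d)$. For $d=3$, what is missing is the conjectured matching lower bound. For $d\ge4$, our gain is only a power of $\log\log N$. The main obstacle to extending Section~\ref{sec:three} is that we know no counterpart, in a fixed base and in higher dimensions, of the nets of Section~\ref{ssec:nets}.

\end{document}
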